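\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\C}{\mathcal C}
\newcommand{\NA}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\DeclareMathOperator{\diff}{Diff}
\DeclareMathOperator{\phc}{Phc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\debt}{debt}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[$C^r$ density of stable ergodicity]{Stable ergodicity is $C^r$-dense among nonuniformly Anosov diffeomorphisms}
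\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $2\le r\le\infty$ and in any dimension, every volume preserving nonuniformly Anosov diffeomorphism of class $C^r$ is a $C^r$-limit of diffeomorphisms that are stably ergodic in the $C^1$ topology. No uniformly hyperbolic bundle is required. This answers, in the nonuniformly Anosov case, a question of J.~Rodriguez Hertz on the $C^r$ density of stable ergodicity.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $d$ with a smooth probability volume $m$, and let $\diff^r_m(M)$ be the space of $C^r$ diffeomorphisms preserving $m$. We call $f$ \emph{stably ergodic} if all $g\in\diff^2_m(M)$ in some $C^1$-neighborhood of $f$ are ergodic.

The first examples were the Anosov diffeomorphisms \cite{Ano}. A partially hyperbolic one followed in \cite{GPS}, and Pugh and Shub conjectured that stable ergodicity is $C^r$-dense among partially hyperbolic systems \cite{PS}. This was proved for one-dimensional center in \cite{HHU}, and for $C^1$ approximation in \cite{ACW21}. As reported in \cite{RH}, the remaining cases have recently been announced, with $C^r$ instead of $C^1$ neighborhoods, in work of Feng and Zhu and of Burns, F.~Rodriguez Hertz, J.~Rodriguez Hertz, Ures and Wilkinson.

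Partial hyperbolicity is not necessary. Tahzibi \cite{Tah} showed that the examples of Bonatti and Viana \cite{BV}, which have no uniformly hyperbolic bundle, are stably ergodic. Criteria were given by Andersson \cite{And} and Obata \cite{Oba}. N\'u\~nez, Obata and Rodriguez Hertz \cite{NOR} proved $C^1$ density in an open class of diffeomorphisms of $3$-manifolds, and recorded the conjecture that a $C^1$-generic diffeomorphism with a nonzero exponent is stably ergodic and stably nonuniformly hyperbolic. A proof of that conjecture has been announced in \cite{RH}. It depends on $C^1$ perturbations, and the same paper asks:

\begin{question}[\cite{RH}]
For $r\ge2$, is stable ergodicity $C^r$-dense among the elements of $\diff^r_m(M)$ that have a dominated splitting?
\end{question}

A diffeomorphism is \emph{nonuniformly Anosov} if it has a dominated splitting $TM=E\oplus F$ such that, almost everywhere, the Lyapunov exponents are negative along $E$ and positive along $F$. It is \emph{stably} so if all $C^1$-nearby elements of $\diff^2_m(M)$ are. We need this only on average. Let $\NA^r$ be the set of $f\in\diff^r_m(M)$ that have a dominated splitting $E\oplus F$ with
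\begin{equation}\label{eq.mean}
\int\lambda_{\max}(E)\,dm<0<\int\lambda_{\min}(F)\,dm,
\end{equation}
where $\lambda_{\max}$ and $\lambda_{\min}$ denote the largest and smallest exponent along a bundle. This condition is $C^1$-open. By \cite{ACW16}, it holds on a $C^1$-dense subset of the diffeomorphisms with a dominated splitting. Our main result is the following.

\begin{maintheorem}\label{thmA}
Let $r\in\{2,3,\dots,\infty\}$. Every $f\in\NA^r$ is a $C^r$-limit of elements of $\diff^r_m(M)$ that are stably ergodic and stably nonuniformly Anosov.
\end{maintheorem}

So the maps with both stability properties have the same $C^r$ closure as the nonuniformly Anosov maps, and the conclusion of Theorem \ref{thmA} cannot hold outside that closure. To our knowledge, this is the first $C^r$ density theorem for stable ergodicity that assumes neither a uniformly hyperbolic bundle nor any global topological property. It does not settle the Question outside the closure of $\NA^r$.

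Theorem \ref{thmA} follows from a $C^r$ connecting statement. An \emph{unstable plaque} is a disc of fixed radius, tangent to $F$, centered at a point whose backward orbit contracts $F$ at a prescribed rate. Stable plaques are defined symmetrically. Section \ref{sec.prel} has the precise definitions.

\begin{maintheorem}\label{thmB}
Let $2\le r<\infty$ and $f\in\NA^r$. Arbitrarily $C^r$-close to $f$ there is an ergodic $g\in\diff^r_m(M)$ with a hyperbolic periodic point $p$ such that every unstable plaque meets $W^s(o(p))$ transversely, and every stable plaque meets $W^u(o(p))$ transversely.
\end{maintheorem}

The theorem concerns \emph{every} plaque, including those that are invisible to the volume. This is what makes its conclusion $C^1$-open. The deduction of Theorem \ref{thmA} follows the pattern of \cite{NOR,RH}: plaques of uniform size are fed into the criterion of \cite{HHTU}.

To prove Theorem \ref{thmB} we perturb $f$ at random on a sequence of scales. An entropy inequality shows that, at most times, the distant future of a point of a plaque hardly depends on which small cell it occupies. The independent perturbations in those cells then average out, for all plaques at once. It follows that plaques near a typical one have almost the same statistics. A Hopf argument at small scales, where domination acts like uniform hyperbolicity, makes this local statement global. Random local perturbations go back to \cite{MY,Tsu}, our use of entropy is close to the entropy decrement argument of \cite{Tao}, and the geometry of plaques comes from \cite{ABV}.

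Section \ref{sec.prel} collects the preliminaries. Theorems \ref{thmB} and \ref{thmA} are proved in Sections \ref{sec.B} and \ref{sec.A}. Section \ref{sec.final} contains examples and remarks.

\section{Preliminaries}\label{sec.prel}

An invariant splitting $TM=E\oplus F$ into nonzero bundles is \emph{dominated} if, for some $N$, we have $\|Df^N|_E\|<\|(Df^N|_F)^{-1}\|^{-1}$ everywhere. We write $s=\dim E$ and $u=\dim F$.

\subsection*{Pesin homoclinic classes}
Let $g\in\diff^2_m(M)$, and let $W^+(x)$ and $W^-(x)$ be its Pesin unstable and stable manifolds. For a hyperbolic periodic point $p$ with orbit $o(p)$, put
\[
\phc^+(p)=\{x:W^+(x)\pitchfork W^s(o(p))\ne\emptyset\},
\]
and define $\phc^-(p)$ with $W^-(x)$ and $W^u(o(p))$.

\begin{theorem}[\cite{HHTU}]\label{thm.hhtu}
If $\phc^+(p)$ and $\phc^-(p)$ have positive volume, then they coincide modulo zero and form an ergodic component of $m$.
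\end{theorem}

\begin{theorem}[\cite{Kat}; see \cite{HHTU,AB}]\label{thm.katok}
If $m$ is ergodic and has no zero exponent, there is a hyperbolic periodic point $p$ such that $\phc^+(p)$ and $\phc^-(p)$ have full volume.
\end{theorem}

\subsection*{Cones}

\begin{lemma}\label{lem.cones}
Let $f\in\diff^2_m(M)$ have a dominated splitting $E\oplus F$. There are $\kappa>0$, a metric, $C^1$ functions $\psi,\psi^-$, narrow cone fields $\C^E,\C^F$ and a $C^1$-neighborhood $\U$ of $f$ such that every $g\in\U$ satisfies:
\begin{enumerate}[(a)]
\item $\C^F$ is strictly invariant under $Dg$, and $\C^E$ under $Dg^{-1}$;
\item $|Dg\,v|\ge e^{\psi(x)+10\kappa}|v|$ if $v\in\C^F_x$, and $|Dg\,v|\le e^{\psi(x)-10\kappa}|v|$ if $Dg\,v\in\C^E_{gx}$;
\item the same holds for $(g^{-1},\psi^-)$, with $E$ and $F$ exchanged;
\item $\psi+\psi^-\circ g>0$.
\end{enumerate}
Under \eqref{eq.mean} we can also arrange that $\int\psi\,dm>0$ and $\int\psi^-dm>0$.
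\end{lemma}

\begin{proof}
For large $N$, choose a smooth $\psi_0$ with
\[
\log\|Df^N|_E\|<N\psi_0<-\log\|(Df^N|_F)^{-1}\|.
\]
Under \eqref{eq.mean} the two bounds have integrals of opposite signs, so we can take $\int\psi_0\,dm=0$. Splitting Birkhoff sums into residue classes modulo $N$ shows that the cocycle $e^{-\psi_0}Df$ uniformly contracts $E$ and expands $F$. In a Lyapunov metric it does so in one step, by a factor $e^{13\kappa}$ for some $\kappa>0$. Put $\psi=\psi_0+\kappa$ and $\psi^-=\kappa-\psi_0\circ f^{-1}$.
\end{proof}

Until Section \ref{sec.A}, $g\in\U$ preserves $m$, and $g^{\pm1}$ obey a fixed $C^2$ bound. The letters $C,c$ denote positive constants that depend only on these data and on the fixed choices below. We write $\asymp$ for equality up to such constants, and $S_n(x)=\sum_{i<n}\psi(g^ix)$. Everything we say about $g$ also applies to $g^{-1}$.

Fix a finite atlas in which $m$ is Lebesgue measure and the two families of coordinate planes, of dimensions $u$ and $s$, are tangent to $\C^F$ and $\C^E$. Pieces of these planes are called \emph{flat}. An \emph{$F$-disc} is a small $C^1$ graph over a $u$-dimensional ball, tangent to $\C^F$. Its intrinsic distance is at most $3/2$ times the ambient one. $E$-discs are defined similarly. We use two standard facts from the cone method; see \cite[\S2]{ABV}.
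\begin{enumerate}[(S1)]
\item If the orbits of two points of an $F$-disc stay close, the segment joining them stays in $\C^F$. Its length then obeys the first inequality in Lemma \ref{lem.cones}(b), with $9\kappa$ in place of $10\kappa$. Balls in iterates of an $F$-disc grow at least at the same rate.
\item The bundle $F_g$ is H\"older, and the $i$-th iterate of an $F$-disc makes an angle at most $Ce^{-\kappa i}$ with it. So the Jacobian of $g^n$ along an $F$-disc is $\asymp J_n(x):=|\det Dg^n|_{F_g(x)}|$ at all points $y$ such that $d(g^iy,g^ix)\le C(e^{-\kappa i}+e^{-\kappa(n-i)})$ for $i\le n$.
\end{enumerate}

\subsection*{Plaques}
For $j\le\infty$, let $H^b_j$ be the compact set of $x$ such that $S_i(g^{-i}x)\ge-b$ for all finite $i\le j$. Put $H^b=H^b_\infty$. Fix a small $\delta>0$, and a Lipschitz function $\beta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

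Let $x\in H^1_j$ with $j<\infty$, and let $\Delta$ be a flat $F$-disc centered at $g^{-j}x$. The open ball $D$ of radius $2\delta$ about $x$ in $g^j\Delta$ is a \emph{plaque of age $j$}. Let $\sigma_D$ be the probability on $D$ proportional to $\beta(d(\cdot,x)/\delta)\,g^j_*\vol_\Delta$. For $x\in H^1$, letting $j\to\infty$ gives a plaque $W(x)$ of infinite age, with a measure $\sigma_x$. The $W(x)$ are the \emph{unstable plaques} of Theorem \ref{thmB}; the stable plaques are those of $g^{-1}$. The following properties are standard \cite[\S2]{ABV}.
\begin{enumerate}[(P1)]
\item A plaque of age $j$ extends to radius $100\delta$, and $g^{-i}$ contracts it by the factor $e^{1-9\kappa i}$ for $i\le j$. The sums $S_i\circ g^{-i}$ vary by at most $1/2$ on the plaque, which therefore lies in $H^2_j$.
\item Plaques of age at least $J$ with the same center have measures at Wasserstein distance at most $Ce^{-cJ}$. If the centers of a sequence of plaques tend to $x$ and their ages tend to infinity, then the plaques tend to $W(x)$ in $C^1$, and their measures tend to $\sigma_x$.
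\end{enumerate}

A time $n$ is \emph{high} for $y$ if $S_n(y)\ge1$ and $S_n(y)\ge S_i(y)$ for all $i\le n$. If $y$ lies in a plaque $D$ and $n$ is high for $y$, then $g^ny$ is the center of a plaque in the $n$-th iterate of the extension of $D$. Call its preimage $D(y,n)$. The \emph{core} of $D(y,n)$ is the preimage of the concentric ball of radius $\delta/2$; its volume is $\asymp\vol D(y,n)$. Selecting disjoint cores greedily, in order of increasing time, gives:
\begin{enumerate}[(P3)]
\item[(P3)] If each $y\in Y\subset D$ is given a high time $t(y)$, there is a countable $Y_0\subset Y$ with disjoint cores such that each $y\in Y$ lies in some $D(y_0,t(y_0))$ with $y_0\in Y_0$ and $t(y_0)\le t(y)$.
\end{enumerate}

\subsection*{Tubes}
Fix $\delta_1$ much smaller than $\delta$. Given $L\ge1$, put $R=\delta_1e^{-L}$ and
\[
\varrho_i(x)=\delta_1\exp\bigl(S_i(x)-\max\{L,S_0(x),\dots,S_i(x)\}\bigr).
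\]
The pair $(x,n)$ is \emph{admissible} if $S_i(x)\le L+\kappa i$ for all $i\le n$. In that case we set
\[
V_\lambda(x,n)=\{y:d(g^iy,g^ix)\le\lambda\varrho_i(x)\text{ for }0\le i\le n\},\qquad v(x,n)=\frac{\varrho_n(x)^u}{J_n(x)}.
\]
The corresponding objects for $g^{-1}$ carry a superscript minus sign.

\begin{lemma}\label{lem.tubes}
There is $K\ge1$ such that the following holds for admissible pairs, with constants independent of $L$.
\begin{enumerate}[(a)]
\item If $y\in V_3(x,n)$, then $d(g^iy,g^ix)\le C\delta_1(e^{-\kappa i}+e^{-\kappa(n-i)})$ for $i\le n$.
\item An $F$-disc meets $V_3(x,n)$ in volume at most $Cv(x,n)$. If it has radius $R/2$ and its center is within $R/K$ of $x$, it meets $V_1(x,n)$ in volume at least $cv(x,n)$. Hence $m(V_1)\asymp m(V_3)\asymp R^sv$.
\item Suppose that $n$ is high for $x$ and $S_n(x)\ge L$. For each flat $F$-disc $\Delta$, the set $g^n(\Delta\cap V_3(x,n))$ lies within $\delta/2$ of the center of a plaque of age $n$ in $g^n\Delta$. This center is $Ce^{-\kappa n}$-close to $g^nx$.
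\item Any family of admissible pairs has a subfamily whose sets $V_1$ are disjoint and whose sets $V_3$ cover all the centers.
\item If $(x',n')$ is admissible for $g^{-1}$ and $d(x,x')\le R/2K$, then
\[
m\bigl(V_1(x,n)\cap V_1^-(x',n')\bigr)\ge c\,v(x,n)\,v^-(x',n').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Admissibility gives $Re^{S_i}\le\varrho_ie^{\kappa i}$, and by definition $\varrho_{i+1}\le\varrho_ie^{\psi(g^ix)}$. Let $\Delta$ be an $F$-disc, extended if necessary, that passes within $\lambda R$ of $x$, where $\lambda\le3$.

Pull back a flat $E$-disc through $g^nx$. At time $i$ the preimage contains a disc about $g^ix$ of radius $C\lambda Re^{S_i-9\kappa i}\le C\lambda\varrho_ie^{-8\kappa i}$, and each of these discs is mapped into the next. The one at time $0$ meets $\Delta$, at a point $y$ that satisfies
\[
d(g^iy,g^ix)\le C\lambda\varrho_ie^{-8\kappa i}.
\]
By (S1), $g^n\Delta$ contains the ball of radius $\lambda'\varrho_n$ about $g^ny$, for bounded $\lambda'$, and its preimage at time $i$ has radius at most $\lambda'\varrho_ie^{-9\kappa(n-i)}$.

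For $\lambda$ small and $\lambda'=1/4$, the preimage of this ball lies in $V_1$. For $\lambda=3$ and $\lambda'$ a large constant, it contains $\Delta\cap V_3$, again by (S1). Together with (S2) and Fubini's theorem, this proves (a), (b) and (c).

If $V_1(x,n)$ meets $V_1(x',n')$ and $n\le n'$, then (a) gives $\varrho_i(x')\le2\varrho_i(x)$ for $i\le n$. So $x'\in V_3(x,n)$, and a greedy selection proves (d).

For (e), let $w$ range over the ball of radius $\varrho^-_{n'}/2K$ about $g^{-n'}x'$ in the image under $g^{-n'}$ of a flat $E$-disc through $x'$. Apply the first part of the argument to $g^{-1}$. It shows that the image under $g^{n'}$ of the flat $F$-disc through $w$ contains a disc of radius $R/2$ about $g^{n'}w$, and that this disc lies in $V_1^-(x',n')$. By (b), it meets $V_1(x,n)$ in volume at least $cv(x,n)$. Pulling back by $g^{n'}$ and integrating over $w$, we find that the intersection in (e) has measure at least
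\[
c\,v(x,n)(\varrho^-_{n'})^s/J_{n'}(g^{-n'}x').
\]
Since $g$ preserves volume, $J_{n'}(g^{-n'}x')\asymp J^-_{n'}(x')$.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{sec.B}

Let $f\in\diff^r_m(M)$ have a dominated splitting, with $2\le r<\infty$. Condition \eqref{eq.mean} will be used only in Step 7.

\subsection*{Step 1: the perturbation}
Put
\[
\ell_k=2^{2^k},\qquad\rho_k=e^{-\ell_k},\qquad a_k=\rho_k^{\,r+2},
\]
so that $\ell_{k+1}=\ell_k^2$. Let $\Q_k$ be a maximal $\rho_k$-separated subset of $M$; we call its points \emph{cells}. Choose a partition of unity $p^k=(p^k_Q)_{Q\in\Q_k}$ with $p^k_Q$ supported within $2\rho_k$ of $Q$. We regard $p^k$ as a $C/\rho_k$-Lipschitz map from $M$ to $\R^{\Q_k}$. Vectors in such spaces carry the $l^1$ norm $\|\cdot\|$, and $\wedge$ denotes their coordinatewise minimum.

For $Q\in\Q_k$ and $v\in\R^d$, rescale a fixed model in a chart to get a divergence-free field $X_{Q,v}$. We take it linear in $v$, supported within $C\rho_k$ of $Q$, and equal to $v$ within $2\rho_k$ of $Q$. Let $\omega_Q$ be independent random vectors with a fixed smooth compactly supported density; for $Q\in\Q_k$ we call them the \emph{variables of level $k$}. Let $h_k$ be the composition of the time-one maps of the fields $a_kX_{Q,\omega_Q}$, $Q\in\Q_k$, arranged in boundedly many layers with disjoint supports. Then $h_k$ is $C\rho_k$-close to the identity in $C^{r+1}$. Therefore
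\[
g=\lim_{k\to\infty}h_{k_1}\circ h_{k_1+1}\circ\dots\circ h_k\circ f
\]
belongs to $\diff^r_m(M)$, and it is as $C^r$-close to $f$ as we wish when $k_1$ is large.

Fix the variables of all levels other than $k$. Then $g$ is the composition of $h_k$ with two fixed, uniformly bi-Lipschitz maps, and so:
\begin{enumerate}[(N1)]
\item Each variable of level $k$ affects $g$ only on a fixed \emph{region} of diameter at most $C\rho_k$. Any ball of radius $\rho_k$ meets boundedly many regions.
\item If $d(z,z')\le c\rho_k$, there is a variable whose region contains $z$ and $z'$ with the following property. Given all the other variables, the laws of $gz$ and $gz'$ are within $Cd(z,z')/a_k$ in total variation.
\end{enumerate}
Property (N2) holds because that variable acts as a translation by $a_k\omega_Q$. Both properties also hold for $g^{-1}$.

\subsection*{Step 2: few points come close to their own past}
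When $k$ is fixed we write
\[
\ell=\ell_k,\qquad\rho=\rho_k,\qquad\eta=\rho^{1/2},\qquad b=b_k=\ell_k^{1/2}.
\]
A quantity is \emph{negligible} if it is at most $e^{-c\ell}$ for large $k$. It remains so after multiplication by $\ell^Ce^{Cb}$. Define
\[
\debt_j(y)=\max_{i\le j}S_i(y)-S_j(y).
\]
Let $D$ be a plaque of age $J$, and let $y\in D$ satisfy $\debt_j(y)\le b$. By (S1), the $j$-th iterate of the extension of $D$ contains the ball of radius $\delta e^{-b}$ about $g^jy$. On this ball the distortion is bounded, and
\begin{equation}\label{eq.ball}
g^{-i}\text{ is }e^{b+2-9\kappa i}\text{-Lipschitz for }i\le j+J.
\end{equation}
Cover the points $g^jy$ of this kind, with bounded overlap, by such balls of any one radius at most $\delta e^{-b}$. We see that a set that fills a negligible proportion of each ball contributes negligibly to $\sigma_D\{\debt_j\le b\}$.

\begin{lemma}\label{lem.past}
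Let $\ell^8\le j\le\ell^{17}$. The set of $y\in D$ such that $\debt_j(y)\le b$ and $d(g^jy,g^{j-i}y)\le20\eta$ for some $1\le i\le\min\{j+J,\ell^{18}\}$ has negligible $\sigma_D$-measure.
\end{lemma}

\begin{proof}
Let $i_0=\lceil(b+4)/\kappa\rceil$. If $d(z,g^{-i}z)\le20\eta$ with $i<i_0$, then $d(z,g^{-i'}z)\le e^{Cb}\eta$ for a multiple $i'\in[i_0,2i_0)$ of $i$. For $i\ge i_0$, the map $g^{-i}$ at least halves distances in a ball as in \eqref{eq.ball}. So the set $\{z:d(z,g^{-i}z)\le e^{Cb}\eta\}$ meets that ball in a set of diameter at most $4e^{Cb}\eta$. Take balls of radius $\delta e^{-b}$ and sum over $i$.
\end{proof}

\subsection*{Step 3: the perturbation averages out}
Let $I_k$ be the set of integers in $(\ell_k^8,2\ell_k^8]$. For $j\in I_k$ put $\gamma_j=\beta(\debt_j/b_k)$.

Fix a maximal $\eta$-separated subset of $M$, whose points we call \emph{clusters}. Assign each $Q\in\Q_k$ to a nearest cluster $B(Q)$. For a cluster $B$, let $\Omega_B$ be the family of variables of level $k$ whose regions come within $2\eta$ of $B$. Let $\E_B$ denote integration over $\Omega_B$, with all other variables fixed. Put $\theta_B=1-\beta(d(\cdot,B)/6\eta)$. At points where $\theta_B>0$, the map $g$ does not depend on $\Omega_B$.

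For $t\ge1$ define maps from $M$ to $\R^{\Q_{k+2}}$ by
\begin{align*}
\Phi_{B,t}(z)&=\beta\Bigl(\frac{4\debt_{t-1}(gz)}{b_{k+1}}\Bigr)\prod_{i=1}^{t}\theta_B(g^iz)\cdot p^{k+2}(g^tz),\\
\Psi_t&=\sum_{Q\in\Q_k}p^k_Q\,\Phi_{B(Q),t},\qquad P_t=\sum_{Q\in\Q_k}p^k_Q\,\E_{B(Q)}\Phi_{B(Q),t}.
\end{align*}
Thus $\Psi_t(z)$ records the position of $g^tz$ at a very fine scale, unless the orbit returns near $z$ or ends with a large debt. The map $P_t$ is its average over the perturbation near $z$. Because of the factors $\theta_B$, we can write $\Phi_{B,t}=\hat\Phi\circ g$ with $\hat\Phi$ independent of $\Omega_B$. Hence, by (N2),
\begin{equation}\label{eq.lip}
P_t\text{ is }C/a_k\text{-Lipschitz, uniformly in }t.
\end{equation}

\begin{proposition}\label{prop.key}
Almost surely, for all large $k$, all plaques $D$ and all $n\in I_{k+1}$,
\[
\avg_{j\in I_k}\Bigl\|\int\gamma_j\cdot(\Psi_{n-j}-P_{n-j})\circ g^j\,d\sigma_D\Bigr\|\le\frac C{\ell_k}.
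\]
\end{proposition}

\begin{proof}
The integrands are $e^{C\ell^{16}}$-Lipschitz. By (P2) we may therefore assume that $D$ has age $J\le\ell^{17}$. Let $z_0,\dots,z_J$ be the orbit segment that ends at the center of $D$, and let $\Delta$ be the flat disc at $z_0$. By (S1),
\begin{gather*}
\sigma_D=Z^{-1}g^J_*(w\vol_\Delta),\qquad Z\ge e^{-C\ell^{17}},\\
w(y)=\beta\Bigl(\frac{d(g^Jy,z_J)}{\delta}\Bigr)\prod_{i<J}\beta\Bigl(\frac{d(g^iy,z_i)}{20\delta}\Bigr).
\end{gather*}

\emph{Entropy.} It suffices to average over one residue class $j_1<\dots<j_T$ of $I_k$ modulo $\ell^2$. Here $T=\ell^6$. Draw $y$ with law $\sigma_D$. Given $y$, draw independently $Q_t\in\Q_k$ with law $p^k(g^{j_t}y)$, for $t\le T$, and $Y\in\Q_{k+2}$ with law $p^{k+2}(g^ny)$. Put $G_t=(Q_1,\dots,Q_{t-1},B(Q_t))$. The chain rule for mutual information gives
\[
\sum_tI(Y;Q_t\mid G_t)\le\sum_tI(Y;Q_t\mid Q_1,\dots,Q_{t-1})\le\log\#\Q_{k+2}\le C\ell^4.
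\]
By the inequalities of Pinsker and Jensen,
\begin{equation}\label{eq.pinsker}
\avg_t\ \E\bigl\|\law(Y\mid G_t,Q_t)-\law(Y\mid G_t)\bigr\|\le C/\ell.
\end{equation}

Fix $t$ and write $j=j_t$. Fix a value $G=(Q_1,\dots,Q_{t-1},B)$ of $G_t$. Let $W$ be its probability, and let $q=\law(Y\mid G_t=G)$. For a cell $Q$ assigned to $B$, let $W_Q$ be the probability of $\{G_t=G,\ Q_t=Q\}$, and let $F_Q$ be $W_Q$ times the law of $Y$ on that event. Put
\[
\eps_G=\sum_Q\|F_Q-W_Qq\|.
\]
The expectation in \eqref{eq.pinsker} equals $\sum_G\eps_G$. There are at most $e^{C\ell^7}$ values of $G$, so we may ignore those with $W<e^{-\ell^{17}}$.

\emph{Truncation.} Define
\begin{gather*}
\sigma_G=\gamma_j\prod_{t'<t}p^k_{Q_{t'}}\circ g^{j_{t'}}\prod_{i=-J}^{j-1}\theta_B\circ g^i\cdot\sigma_D,\qquad
w_Q=\int p_Q^k\circ g^j\,d\sigma_G\le W_Q,\\
X_Q=\min\{1,\rho^{1/8}W/w_Q\}\int(p^k_Q\,\Phi_{B,n-j})\circ g^j\,d\sigma_G.
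\end{gather*}
Then $0\le X_Q\le F_Q$. Define $\bar X_Q$ in the same way, with $\E_B\Phi_{B,n-j}$ in place of $\Phi_{B,n-j}$.

Call $Q$ \emph{heavy} for $G$ if $W_Q>\rho^{1/8}W$, and let $h_G$ be the sum of $w_Q$ over the heavy cells. We claim that $\sum_Gh_G$ is negligible. Use the balls of Step 2 with radius $\eta$. Since $j-j_{t-1}\ge\ell^2$, \eqref{eq.ball} shows that the law of $(Q_1,\dots,Q_{t-1})$ given $y$ changes negligibly as $g^jy$ moves in one ball. A ball involves boundedly many clusters. So for each fixed $(Q_1,\dots,Q_{t-1})$ it meets at most $C\rho^{-1/8}$ heavy cells, each in a proportion at most $C\rho/\eta=C\rho^{1/2}$. This proves the claim.

The minimum in $X_Q$ is $1$ unless $Q$ is heavy. By Lemma \ref{lem.past}, the factors $\theta_B$ in $\sigma_G$ remove negligible mass in total. Hence, up to a negligible error, the integral in the proposition is $\sum_G\sum_Q(X_Q-\bar X_Q)$.

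Now consider the square function
\[
\mathcal S=\sum_{Q'\in\Q_{k+2}}\Bigl(\sum_QX_Q(Q')^2\Bigr)^{1/2}.
\]
We have $X_Q\le W_Qq+|F_Q-W_Qq|$ for the cells that are not heavy, and $\|X_Q\|\le w_Q$ for the heavy ones. Therefore
\begin{equation}\label{eq.square}
\mathcal S\le\rho^{1/16}W+\eps_G+h_G.
\end{equation}
In view of \eqref{eq.pinsker} and \eqref{eq.square}, it remains to prove that almost surely, for large $k$ and for all the above data,
\begin{equation}\label{eq.conc}
\Bigl\|\sum_Q(X_Q-\bar X_Q)\Bigr\|\le C\mathcal S+C\rho^{1/32}W.
\end{equation}

\emph{Concentration.} Multiply \eqref{eq.conc} by $Z$. We regard the chart, $J$, the points $z_0,\dots,z_J$, the times, $G$, and the number $W'=ZW\in[e^{-C\ell^{17}},C]$ as free parameters. In particular, the $z_i$ need not form an orbit. Fix deterministic values of the parameters, and condition on all the variables outside $\Omega_B$.

Because of the factors $\theta_B$, the measure $g^j_*(Z\sigma_G)$ does not depend on $\Omega_B$. The same then holds for the numbers $Zw_Q$ and for the truncation factors. Consequently $Z\bar X_Q=\E_B(ZX_Q)$. We only need parameters for which $\sum_QZw_Q\le2W'$.

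By (N1), each $ZX_Q$ depends on boundedly many variables, and each variable affects boundedly many $ZX_Q$. So the cells split into boundedly many classes, within each of which the $ZX_Q$ are independent. Symmetrization and the Cauchy--Schwarz inequality, applied to each coordinate in each class, give
\[
\E_B\Bigl\|\sum_Q(ZX_Q-Z\bar X_Q)\Bigr\|\le C\,\E_B(Z\mathcal S).
\]

McDiarmid's inequality \cite{McD} says the following. If changing the $i$-th of several independent variables changes a function by at most $c_i$, then the function deviates from its mean by more than $\tau$ with probability at most $2\exp(-2\tau^2/\sum c_i^2)$. Here $\|ZX_Q\|\le\min\{Zw_Q,\rho^{1/8}W'\}$. So both the norm above and $Z\mathcal S$ satisfy $\sum c_i^2\le C\rho^{1/8}W'^2$. Taking $\tau=\rho^{1/32}W'$, we find that \eqref{eq.conc} fails with probability at most $4\exp(-c\rho^{-1/16})$.

The discrete parameters take at most $\exp(\ell^C)$ values. There are at most $\ell^C$ continuous ones, and all our quantities are $\exp(\ell^C)$-Lipschitz in them. It is therefore enough to check \eqref{eq.conc} on a net of $\exp(\ell^{C'})$ parameter values. Since $\rho^{-1/16}=e^{\ell/16}$, the Borel--Cantelli lemma concludes the proof.
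\end{proof}

From now on we fix $g$ such that Proposition \ref{prop.key} holds for both $g$ and $g^{-1}$.

\subsection*{Step 4: attracting points}
A point $y$ is \emph{regular} if its forward empirical measures converge to an ergodic measure $\mu_y$. We call $x\in H^0$ \emph{attracting} if there is an ergodic measure $\mu^x$ with the following properties.
\begin{enumerate}[(i)]
\item $\sigma_x$-almost every $y$ is regular, with $\mu_y=\mu^x$.
\item Given $\eps>0$, let $D$ be a plaque whose center is close enough to $x$ and whose age is large enough. If $\sigma_D$-almost every point is regular, then $\sigma_D\{y:\mu_y=\mu^x\}\ge1-\eps$.
\end{enumerate}

\begin{proposition}\label{prop.attr}
Let $\mu$ be a finite invariant measure, and let $\nu$ be a measure on $H^0$ such that $\int\sigma_x\,d\nu(x)\le C\mu$. Then $\nu$-almost every point is attracting.
\end{proposition}

\begin{proof}
For $\mu$-almost every point, the forward and backward empirical measures have the same ergodic limit. The backward limit is constant on $W(x)$. This gives (i).

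For a plaque measure $\sigma$, and for $j\in I_k$ and $n\in I_{k+1}$, put
\[
\lambda_j(\sigma)=\int\gamma_j\cdot p^{k+1}\circ g^j\,d\sigma,\qquad
\Lambda_{j,n}(\sigma)=\int\gamma_j\cdot\Psi_{n-j}\circ g^j\,d\sigma,
\]
and let $e_k(\sigma)=\avg_{j,n}(1-\|\Lambda_{j,n}(\sigma)\|)$. Where the integrand of $\Lambda_{j,n}$ is nonzero, we have $\debt_n\le b_k+C+b_{k+1}/4\le b_{k+1}/2$. Hence $\Lambda_{j,n}(\sigma)\le\lambda_n(\sigma)$.

\emph{Passing to the next scale.} Write $P\lambda=\sum_{Q\in\Q_{k+1}}\lambda(Q)P_{n-j}(Q)$. This operator is positive and has norm at most $1$. Since $\rho_{k+1}/a_k$ is negligible, \eqref{eq.lip} and Proposition \ref{prop.key} show that $\Lambda_{j,n}(\sigma)$ and $P\lambda_j(\sigma)$ differ by at most $C/\ell_k$, on average over $j$.

Let $\sigma'$ be a second plaque measure, and use primes for its vectors. Up to errors whose average over $j$ is at most $C/\ell_k$,
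\begin{align*}
\|\lambda_n\wedge\lambda'_n\|&\ge\|P\lambda_j\wedge P\lambda'_j\|\ge\|P(\lambda_j\wedge\lambda'_j)\|\\
&\ge\|P\lambda_j\|-\bigl(1-\|\lambda_j\wedge\lambda'_j\|\bigr)\ge\|\Lambda_{j,n}\|-\bigl(1-\|\lambda_j\wedge\lambda'_j\|\bigr).
\end{align*}
So the numbers $d_k=\avg_{j\in I_k}(1-\|\lambda_j\wedge\lambda_j'\|)$ satisfy, for large $k$,
\begin{equation}\label{eq.rec}
d_{k+1}\le d_k+e_k(\sigma)+C/\ell_k.
\end{equation}
Note that only the error term of $\sigma$ appears, and not that of $\sigma'$.

\emph{The errors are summable.} Let $N_k=2\ell_k^{16}$. Let $\alpha(z)$ be the least $i\ge0$ with $g^{-i}z\in H^2$. For $y\in W(x)\subset H^2$ we have $\alpha(g^iy)\le i$ and $\debt_i(y)\le2+C\alpha(g^iy)$. So if $i\le2N_k$ and $\debt_i(y)>b_k/8$, then $g^iy$ belongs to
\[
A_k=\{z:cb_k\le\alpha(z)\le2N_k\}.
\]
Each point lies in boundedly many of the sets $A_k$. Hence $\sum_k\mu(A_k)<\infty$.

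Let $Z_k$ be the set of $z$ with these two properties:
\begin{itemize}
\item none of $g^{-1}z,\dots,g^{-N_k}z$ is within $16\eta$ of $z$;
\item some of $gz,\dots,g^{N_k}z$ is within $8\eta$ of $z$, and the first such point $z'$ lies in $A_k$.
\end{itemize}
If two points of $Z_k$ had the same $z'$, the later of the two would violate the first property. So $z\mapsto z'$ is injective. It is piecewise an iterate of $g$, and therefore $\mu(Z_k)\le\mu(A_k)$.

Remove from $W(x)$ the negligible sets given by Lemma \ref{lem.past} for all times in $[\ell_k^8,2N_k]$. Let $y$ be a remaining point with $g^jy\notin A_k$ and $g^ny\notin A_k$. Then both debt cutoffs in $\Lambda_{j,n}$ equal $1$ at $y$. If one of the factors $\theta_B$ is less than $1$, then $z=g^jy$ returns within $8\eta$ of itself. The return point $z'$ is close to its own past, so its debt exceeds $b_k$ and $z'\in A_k$. The debt at $z$ is small, so $z$ is not close to its own past. Thus $z\in Z_k$.

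It follows that $\int e_k(\sigma_x)\,d\nu\le C\mu(A_k)+Ce^{-c\ell_k}$. Hence $\sum_ke_k(\sigma_x)<\infty$ for $\nu$-almost every $x$.

\emph{Conclusion.} Fix such an $x$, and put $\sigma=\sigma_x$. Choose a large $k_0$ with $\sum_{k\ge k_0}(e_k(\sigma)+C/\ell_k)<\eps$. Since $\|\lambda_j\|\ge\|\Lambda_{j,n}\|$, property (P2) gives $d_{k_0}<2\eps$ whenever $\sigma'=\sigma_D$ and $D$ is as in (ii). By \eqref{eq.rec}, $d_k<3\eps$ for all $k\ge k_0$. So for continuous $\phi$ with $|\phi|\le1$,
\[
\limsup_{k\to\infty}\Bigl|\avg_{j\in I_k}\int\phi\circ g^j\,d(\sigma-\sigma')\Bigr|\le6\eps.
\]
This says that $\mu^x$ and $\int\mu_y\,d\sigma'(y)$ are within $6\eps$ in total variation. Evaluating both on the set $\{y:\mu_y=\mu^x\}$ gives (ii), with $6\eps$ in place of $\eps$.
\end{proof}

\subsection*{Step 5: capture}
Suppose that each attracting point $x$ has been given an open neighborhood $O(x)$ and an integer $n(x)$. We say that $y$ is \emph{captured} at time $n$ if $n$ is high for $y$ and, for some attracting $x$, we have $n\ge n(x)$ and $g^ny\in O(x)$. For $h\ge0$, let $q(h)$ be the supremum, over all plaques $D$, of the proportion of points $y\in D$ for which there is $i$ with
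\begin{equation}\label{eq.escape}
S_i(y)>h+\kappa i\quad\text{and}\quad y\text{ is not captured before time }i.
\end{equation}

\begin{lemma}\label{lem.capture}
For any choice of the $O(x)$ and $n(x)$, we have $q(h)\to0$ as $h\to\infty$.
\end{lemma}

\begin{proof}
Fix $\zeta>0$. We claim that the following holds for large $N$ and every plaque $D$. Consider disjoint cores of sets $D(y,t)$ with $t\ge N$, whose centers $y$ are not captured up to time $N$ and satisfy $\max_{i\le N}S_i(y)\ge\kappa N/4$. Then their total volume is at most $\zeta$.

Suppose not, along a sequence $N\to\infty$. Each center has at least $cN$ high times in $[\sqrt N,N]$. For each of these times $i$, give the plaque centered at $g^iy$ the weight $N^{-1}\vol(\text{core})$. This defines a measure $\nu_N$ on plaques, of mass at least $c\zeta$. Let $\mu_N$ be the average of the first $N$ images of the volume on the extension of $D$.

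For fixed $i$, the cores whose sets $D(y,i)$ contain a given point are disjoint, and they lie in a set of volume $\asymp\vol D(y,i)$. So bounded distortion gives $\int\sigma_{D'}\,d\nu_N(D')\le C\mu_N$. In the limit we obtain measures $\nu\ne0$ and $\mu$ as in Proposition \ref{prop.attr}, with $\nu(O(x))=0$ for every attracting $x$. Countably many $O(x)$ cover the attracting points, so this contradicts that proposition. The claim is proved.

Let $q_n(h)$ be defined like $q(h)$, with the restriction $i\le n$. Take $C_0$ large and $h\ge C_0N$. To each $y$ satisfying \eqref{eq.escape}, with $i$ minimal, assign its first high time $t\ge N$. Then $t<i$ and $S_t(y)\le C_0N-1$. If $\max_{i'\le N}S_{i'}(y)<\kappa N/4$, we even have $S_t(y)\le\kappa N/2-1$.

Apply (P3), and let $y\in D(y_0,t_0)$ with $t_0\le t(y)$. By (P1), a capture of $g^{t_0}y$ is also a capture of $y$. So $g^{t_0}y$ satisfies \eqref{eq.escape} in the new plaque, with $h$ replaced by $h+\kappa t_0-S_{t_0}(y)$. The claim and bounded distortion now give
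\[
q_n(h)\le C\zeta\,q_{n-1}(h-C_0N)+C\,q_{n-1}(h+\kappa N/2),
\]
where $C$ does not depend on $\zeta$ or $N$. Choose $A$ with $Ce^{-A\kappa/2}\le\frac12$, then $\zeta$ with $C\zeta e^{AC_0}\le\frac12$, and then $N$. Induction on $n$ yields $q_n(h)\le e^{A(C_0-h/N)}$ for all $h\ge0$.
\end{proof}

\subsection*{Step 6: ergodicity}

\begin{proposition}\label{prop.erg}
The diffeomorphism $g$ is ergodic.
\end{proposition}

\begin{proof}
Otherwise there is a continuous $\phi$ such that $\int\phi\,d\mu_y\ne0$ almost everywhere and both signs occur with positive volume. Call this sign the \emph{color} of $y$. It is almost everywhere the same for $g$ and for $g^{-1}$.

Fix $\eps>0$. Choose $O(x)$ and $n(x)$ so that property (ii) of Step 4 applies to the plaques of Lemma \ref{lem.tubes}(c) at any capture time. Let $L$ be large and $R=\delta_1e^{-L}$. By the density theorem and the connectedness of $M$, there is a ball $U$ of radius $R/4K$ in which each color has density $1/2$.

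\emph{Most points of $U$ are of one of two types.} Type 1 consists of the $y$ such that $(y,n)$ is admissible for all $n$. Type 2 consists of the $y$ that are captured at a time $n$ for which $(y,n)$ is admissible and $S_n(y)\ge L$.

Indeed, on each flat $F$-disc through $U$, assign to each remaining point its first time $t$ with $S_t\ge L$, and apply (P3). We have $t\ge cL$, and the selected sets have total volume at most $CR^u$. In the new plaques, the remaining points satisfy \eqref{eq.escape} with $h=\kappa t-C$. So they fill a proportion at most $Cq(cL)$ of $U$. By Lemma \ref{lem.capture}, this is less than $\eps$ for large $L$.

\emph{The tubes are almost of one color.} For $y$ of type 2, captured near $x$, give $V_3(y,n)$ the sign of $\int\phi\,d\mu^x$ as its color (either color if the integral vanishes). By Lemma \ref{lem.tubes}(b),(c), property (ii) and Fubini's theorem, the points of the wrong color fill a proportion at most $C\eps$ of this tube.

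For type 1 we use a single, very large $n$. There is $\xi>0$ such that, for all large $n$ and outside a set of measure $\eps R^d$, the $n$-th Birkhoff average of $\phi$ has the correct sign and has modulus greater than $\xi$. Discard the centers that lie in this set. By Lemma \ref{lem.tubes}(a), the average oscillates by less than $\xi$ on $V_3(y,n)$, so it has a constant sign there. We take that sign as the color of the tube. All points of the wrong color in these tubes lie in the exceptional set.

\emph{Crossing the tubes.} Use Lemma \ref{lem.tubes}(d) to select disjoint tubes $V_1$ whose enlargements $V_3$ cover all of $U$ except a proportion $C\eps$. The enlargements have total measure at most $CR^d$, so their points of the wrong color have measure at most $C\eps R^d$. Half of $U$ is positive. So, for small $\eps$, the positive tubes have total measure at least $cR^d$. By Lemma \ref{lem.tubes}(b), they satisfy $\sum v\ge cR^u$.

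The same argument for $g^{-1}$ gives disjoint negative tubes $V_1^-$ with $\sum v^-\ge cR^s$. By Lemma \ref{lem.tubes}(e), the union of the positive tubes $V_1$ meets the union of the negative tubes $V_1^-$ in measure at least $cR^d$. Every point of this intersection has the wrong color in one of its two tubes. Hence $cR^d\le C\eps R^d$, with constants independent of $\eps$. This is absurd.
\end{proof}

\subsection*{Step 7: every plaque meets the stable manifold}
Now assume \eqref{eq.mean}, so that $\psi$ and $\psi^-$ have positive integrals. By Lemma \ref{lem.cones} and ergodicity, $g$ is nonuniformly Anosov. Let $p$ be given by Theorem \ref{thm.katok}. It has stable index $s$, so $W^s:=W^s(o(p))$ is tangent to $E_g$. Every intersection of $W^s$ with a plaque is therefore transverse.

For almost every $z$, the distance from $z$ to $W^s\cap W^+(z)$, measured inside $W^+(z)$, is finite. It tends to zero along the backward orbit of $z$, so by recurrence it vanishes almost everywhere. In particular, $W(z)$ meets $W^s$ for almost every $z\in H^0$.

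\begin{lemma}\label{lem.cross}
Suppose that a compact subset of a plaque $D$ contains points $y_n$ whose empirical measures at time $n$ converge to $m$. Then $D$ meets $W^s$.
\end{lemma}

\begin{proof}
Since $\int\psi\,dm>0$, the point $y_n$ has at least $cn$ high times up to $n$. The part of its empirical measure carried by those times accumulates on a nonzero measure on $H^0$ that is bounded by $m$. The support of this measure contains a point $z$ such that $W(z)$ meets $W^s$. By (P2), some $g^iD(y_n,i)$ with $i$ large meets $W^s$. For large $i$ we have $D(y_n,i)\subset D$.
\end{proof}

Let $x$ be attracting. By Fubini's theorem, there are plaques with center arbitrarily close to $x$, and arbitrarily large age, on which $\mu_y=m$ almost everywhere. Property (ii) then forces $\mu^x=m$. By (i) and Lemma \ref{lem.cross}, $W(x)$ meets $W^s$. So we can choose $O(x)$, and a large $n(x)$, such that every plaque of age at least $n(x)$ centered in $O(x)$ meets $W^s$.

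Let $D$ be any unstable plaque, and suppose that it misses $W^s$. Let $D'$ be the concentric ball of radius $\delta$. No point of $D'$ is ever captured. By Lemma \ref{lem.capture}, there are $L$ and a set $Y\subset D'$ of positive volume such that $(y,n)$ is admissible for all $y\in Y$ and all $n$.

For each $n$, select disjoint tubes $V_1(y,n)$ with $y\in Y$ whose enlargements cover $Y$. By Lemma \ref{lem.tubes}(b), they satisfy $\sum v\ge c\vol(Y)$. Their union therefore has measure at least $cR^s\vol(Y)$, independently of $n$. By the ergodic theorem, these unions contain points whose empirical measures at time $n$ converge to $m$. By Lemma \ref{lem.tubes}(a), the same holds for the centers of the corresponding tubes. This contradicts Lemma \ref{lem.cross}.

Stable plaques are treated by applying the argument to $g^{-1}$, with the same $p$. Theorem \ref{thmB} is proved. \qed

\section{Proof of Theorem \ref{thmA}}\label{sec.A}

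Suppose first that $r<\infty$, and let $g$ and $p$ be given by Theorem \ref{thmB}. The sets $H^0(g')$ and the unstable plaques are defined for every $g'\in\U$, with the same radius, because their construction only uses Lemma \ref{lem.cones}.

We claim that, for $g'$ sufficiently $C^1$-close to $g$, every plaque $W_{g'}(x)$ with $x\in H^0(g')$ meets $W^s(o(p_{g'}))$ transversely. Here $p_{g'}$ is the continuation of $p$. If not, there are $g_n\to g$ and $x_n\in H^0(g_n)$ for which this fails, and we may assume that $x_n\to x\in H^0(g)$. The plaques $W_{g_n}(x_n)$ are tangent to $F_{g_n}$ and are uniformly contracted in the past, so they converge in $C^1$ to $W_g(x)$. This plaque meets $W^s(o(p))$ transversely, and such intersections persist. This contradiction proves the claim. The same holds for stable plaques.

Now let $g'\in\diff^2_m(M)$ be that close to $g$. Write $\bar\psi$ and $\bar\psi^-$ for the Birkhoff averages of $\psi$ and $\psi^-$ under $g'$. If $\bar\psi(x)>0$, the backward sums of $\psi$ tend to $+\infty$, and at the time of their minimum the orbit of $x$ lies in $H^0(g')$. The plaque there is contained in the Pesin unstable manifold. So, modulo zero,
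\[
\{\bar\psi>0\}\subset\phc^+(p_{g'}),\qquad\{\bar\psi^->0\}\subset\phc^-(p_{g'}).
\]
The two sets on the left have positive volume, because $\psi$ and $\psi^-$ have positive integrals. Their union has full volume, by Lemma \ref{lem.cones}(d). Theorem \ref{thm.hhtu} shows that $g'$ is ergodic. By Lemma \ref{lem.cones}(b),(c), its exponents are then at least $10\kappa$ along $F_{g'}$ and at most $-10\kappa$ along $E_{g'}$. Thus $g$ is stably ergodic and stably nonuniformly Anosov.

For $r=\infty$, run the construction with an arbitrary finite $r'\ge2$. The finite compositions $h_{k_1}\circ\dots\circ h_k\circ f$ are smooth and converge to $g$ in $C^{r'}$. For large $k$ they lie in the $C^1$-neighborhood of $g$ found above. \qed

\section{New examples and final remarks}\label{sec.final}

\subsection*{Large deformations of Anosov maps}
In \cite{BV,Tah} an Anosov map is modified in small balls, under restrictions on the derivative there. Theorem \ref{thmA} applies to any conservative deformation that keeps a dominated splitting and satisfies, for some $N$,
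\[
\int\log\|Df^N|_E\|\,dm<0,\qquad\int\log\|(Df^N|_F)^{-1}\|\,dm<0.
\]
No condition is imposed on the support of the deformation or on the periodic orbits it creates. The manifold and the isotopy class play no role either.

\subsection*{Dimension three}
For a splitting $E^{cs}\oplus E^{uu}$ on a $3$-manifold, condition \eqref{eq.mean} says only that the middle exponent has negative integral. Under this condition, the density theorem of \cite{NOR} holds in every $C^r$ topology, without the partial hyperbolicity assumed there away from a neighborhood of a periodic point. For partially hyperbolic systems, negative central exponents were used in a related way in \cite{BDP}, together with accessibility.

\subsection*{A generic statement}
For generic maps it is enough to know the signs of the exponents on a set of positive volume.

\begin{corollary}
Let $2\le r\le\infty$. A generic $f\in\diff^r_m(M)$ has the following property. Suppose that $f$ has a dominated splitting $E\oplus F$ and that, on a set of positive volume, its exponents are negative along $E$ and positive along $F$. Then $f$ is stably ergodic and stably nonuniformly Anosov.
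\end{corollary}

\begin{proof}
Ergodicity is a countable intersection of $C^0$-open conditions on Birkhoff averages. Proposition \ref{prop.erg} does not use \eqref{eq.mean}. So each of these conditions is $C^r$-dense among the maps with a dominated splitting; for $r=\infty$ we use finite compositions, as in Section \ref{sec.A}. A generic $f$ as in the statement is therefore ergodic, and hence lies in $\NA^r$. By Theorem \ref{thmA}, the conclusion holds on an open and dense subset of $\NA^r$.
\end{proof}

\subsection*{What remains}
Our proof leaves the Question open for those $C^r$-generic maps with a dominated splitting whose volume has a zero exponent, or whose splitting into positive and negative exponents is not dominated. Steps 1--6 still apply to the perturbations of such maps. What is missing is a replacement for the transverse intersections of Step 7, which made the conclusion $C^1$-open.

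\end{document}
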